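\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}

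\title[Electrons in high Landau levels]{Semi-classical limit and charge density waves for electrons in high Landau levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study electrons in a partially filled Landau level of index $n$, in the thermodynamic limit, with hard-core, short-range or screened Coulomb repulsion. We prove that Hartree-Fock theory becomes exact as $n\to\infty$, at every filling and every temperature including zero, and that equilibrium states converge to minimizers of an explicit classical functional. Below a critical temperature they are charge density waves on the scale of the cyclotron radius, as predicted by Koulakov, Fogler and Shklovskii and by Moessner and Chalker. At half filling we compute the critical temperature. For the hard-core and the weakly coupled Coulomb model we show that the waves which set in there are stripes.
\end{abstract}

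\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The system studied here consists of $N$ spin-polarized electrons on the torus $\T=\R^2/L\Z^2$, subject to a perpendicular homogeneous magnetic field and restricted to the Landau level of index $n$. The magnetic length is our unit of length. Thus $L^2=2\pi M$, where the integer $M$ is the number of flux quanta, and the cyclotron radius is $R=\sqrt{2n+1}$. We fix a filling $\nu\in(0,1)$ and a temperature $T\geq0$, put $N=\lfloor\nu M\rfloor$, and let first $M$ and then $n$ tend to infinity.

\subsection{The quantum mechanical model}
Let $\h$ be the lowest Landau level on $\T$, which has dimension $M$. Separating the cyclotron motion from the guiding centre identifies the one-particle space with $\ell^2(\mathbb N_0)\otimes\h$, and the $n$'th level with $e_n\otimes\h$. For $q\in\T^*=(2\pi/L)\Z^2$ one has the standard formulas (see \cite{Hal85})
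\[
e^{iq\cdot x}=D(q)\otimes\tau_q,\qquad
\langle e_n,D(q)e_n\rangle=\Phi_n(q):=\cL_n(|q|^2/2)\,e^{-|q|^2/4}.
\]
Here $D(q)$ is the Weyl operator of a harmonic oscillator and $\cL_n$ is the Laguerre polynomial. The magnetic translations $\tau_q$ are unitaries on $\h$ satisfying
\begin{equation}\label{eq:tau}
\tau_0=1,\qquad \tau_q\tau_{q'}=e^{iq\wedge q'/2}\tau_{q+q'},\qquad \tr\tau_q=0\ \text{ unless } q\in L\Z^2 .
\end{equation}
For a real, even, summable function $v$ on $\T^*$ we define on $\bigwedge^N\h$
\[
H[v]=\sum_{1\le i<j\le N}\frac1{L^2}\sum_{q\in\T^*}v(q)\,\tau_q^{(i)}\tau_{-q}^{(j)} .
\]
Our Fourier transform is $\hat g(p)=\int g(x)e^{-ip\cdot x}\dd x$. Electrons in the $n$'th level with pair potential $V_n$ and a neutralizing background have the Hamiltonian
\begin{equation}\label{eq:H}
H_n=H[v_n],\qquad v_n(q)=\hat V_n(q)\Phi_n(q)^2\ \ (q\ne0),\qquad v_n(0)=0 .
\end{equation}
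We treat three interactions. As usual, $J_l$ denotes the Bessel function.
\begin{itemize}
\item[(A)] The hard-core repulsion of \cite{TK,MC}: $\hat V_n(q)=\hat w(q/R)$ with $w=\Delta\delta_0$, so $\hat w(p)=-|p|^2$.
\item[(B)] Short-range repulsion: $\hat V_n(q)=\hat w(q/R)$ with $0\le w\in L^1(\R^2)$ radial and non-zero.
\item[(C)] The Coulomb repulsion screened by the filled levels \cite{AG,KFS}: for some $\kappa>0$,
\[
\hat V_n(q)=\frac{\pi\kappa}{|q|/R+\kappa\,(1-J_0(R|q|)^2)} .
\]
\end{itemize}
In case (C) we put $\hat w(p)=\pi\kappa/(\kappa+|p|)=\pi\kappa\int_0^\infty e^{-t(\kappa+|p|)}\dd t$. Then $w$ is a mixture of Poisson kernels, so it is as in (B). In all cases we write
\[
\hat V_n(q)=\hat w(q/R)+b_n(q)\quad(q\neq0),\qquad b_n(0)=0,
\]
so that $b_n=0$ in (A) and (B), and $b_n\ge0$ in (C).

\begin{rem}[Relation between parameters]
At fixed electron density, $n\to\infty$ is the limit of a weak magnetic field, and in our units $R$ is also the Fermi momentum. With energies measured in units of the cyclotron energy, a potential that does not depend on the field therefore has the form $R^2w(Rx)$. In (C), $\kappa=\sqrt2\,r_s$ in terms of the usual density parameter. No factor $1/N$ is inserted by hand.
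\end{rem}

For a density matrix $\Gamma$ on $\bigwedge^N\h$ with entropy $S(\Gamma)$, we set
\[
\cG(\Gamma)=\Tr H_n\Gamma-TS(\Gamma),\qquad F(n,M)=\min_\Gamma\cG(\Gamma).
\]
The minimizers are called equilibrium states. They are the Gibbs state if $T>0$ and the ground states if $T=0$. With $s(t)=t\log t+(1-t)\log(1-t)$, the Hartree-Fock free energy $F^{\HF}(n,M)$ is the minimum of
\[
\cG^{\HF}(\gamma)=\frac1{2L^2}\sum_{q\in\T^*}v_n(q)\big(|\tr\tau_q\gamma|^2-\tr\gamma\tau_q\gamma\tau_{-q}\big)+T\tr s(\gamma)
\]
over operators $0\le\gamma\le1$ on $\h$ with $\tr\gamma=N$.

Hartree-Fock theory predicts charge density waves in a partially filled Landau level \cite{FPA}. For $n=0$ this prediction fails at the fillings where the fractional quantum Hall liquids appear. In 1996 Koulakov, Fogler and Shklovskii \cite{KFS,FKS} and Moessner and Chalker \cite{MC} proposed that it is correct for large $n$, with stripes or bubbles whose period is comparable to $R$. This picture is supported by experiments \cite{Lilly}, by exact diagonalization \cite{RHY} and by comparison with trial liquids \cite{FK}; see the review \cite{Fog}. The work closest to ours is \cite{MC}. It argues by diagrammatic expansion, for the interaction (A), that Hartree-Fock theory is exact as $n\to\infty$ in the uniform high-temperature phase of an infinite system, and at all temperatures for a finite system. The ordered phase of the infinite system is discussed there within Hartree-Fock and Landau theory. We know of no earlier proof that Hartree-Fock theory is exact in that phase, or that the many-body equilibrium states are modulated. In the rigorous semi-classical limits for electrons in Landau levels \cite{LSY,FM,Per} the exchange energy is negligible. Here it is of leading order, and it causes the modulation.

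Our lower bound is built on the method of Fournais and Madsen \cite{FM}, which extends \cite{FLS} to strong fields (see \cite{LMT} for positive temperature). One tests the state against coherent states of the Landau level. The Pauli principle bounds the resulting Husimi functions by one, and a classical de Finetti theorem \cite{HS,DF} writes their limits as mixtures of products. This cannot be applied to \eqref{eq:H} directly, since $v_n$ oscillates and extends to momenta of order $R$, which Husimi functions do not resolve. We first use antisymmetry to bound $H_n$ from below by a Hamiltonian with a slowly varying potential that already contains the exchange term (Proposition~\ref{prop:kac}). What remains is a limit of Kac type, related to \cite{LP,Lieb,GP}. For it we use a translation invariant, infinite volume form of the de Finetti argument, together with an entropy bound.

\subsection{The classical theory}
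Let $\varsigma$ be the law of the sum of two independent, uniformly distributed unit vectors in $\R^2$. It has density $(\pi^2|y|\sqrt{4-|y|^2})^{-1}$ on $|y|<2$, and Fourier transform $J_0(|p|)^2$. Put $b=0$ in cases (A) and (B), and
\[
b(p)=\frac{\pi J_0(|p|)^2}{1-J_0(|p|)^2},\qquad b(0)=+\infty,
\]
in case (C). We define radial functions
\begin{equation}\label{eq:K}
X(p)=\int\hat w(y)e^{-ip\cdot y}\dd\varsigma(y),\qquad
K(p)=\frac1{2\pi}\Big(\big(\hat w(0)+b(p)\big)J_0(|p|)^2-X(p)\Big).
\end{equation}
The kernel $K$ is the large $n$ form of the Hartree-Fock potential of \cite{KFS,MC}, with $X$ as its exchange part. We shall also use
\begin{equation}\label{eq:U}
2\pi K=\hat U+bJ_0^2,\qquad
U(y)=\frac{\hat w(0)-\hat w(y)}{\pi^2|y|\sqrt{4-|y|^2}}\,\mathbf 1_{|y|<2}\ \ge0 .
\end{equation}
Note that $U\in L^1(\R^2)$, that $K(0)\in(0,\infty]$, and that $K$ tends to zero at infinity.

\begin{de}[Classical free energy]
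A \emph{profile} is an element of $\mathcal S=\{\mu\in L^\infty(\R^2): 0\le\mu\le1\}$, which is compact in the weak-$*$ topology. Given a translation invariant Borel probability measure $\rP$ on $\mathcal S$, we denote by $\av{\cdot}$ the average over a unit square and over $\rP$. Let $\mathcal P_\nu$ be the set of such measures with $\av\mu=\nu$. The spectral measure $\Sigma_\rP$ is the positive measure, of mass at most $1/4$, determined by
\[
\big\langle(\mu-\nu)\,(\mu(\cdot+y)-\nu)\big\rangle=\int e^{ip\cdot y}\dd\Sigma_\rP(p).
\]
We define
\[
\cF_T(\rP)=\frac12\int K\dd\Sigma_\rP+T\av{s(\mu)},\qquad f(T,\nu)=\inf_{\rP\in\mathcal P_\nu}\cF_T(\rP).
\]
\end{de}

A periodic profile $\mu=\sum_p\mu_pe^{ip\cdot x}$ with $\mu_0=\nu$ is identified with the uniform distribution on its translates. In that case $\Sigma_\rP=\sum_{p\ne0}|\mu_p|^2\delta_p$.

\subsection{Main results}
All statements hold in the three cases (A), (B), (C), unless we say otherwise.

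\begin{theo}[Convergence of the free energy]\label{thm:energy}
Let $T\ge0$ and $0<\nu<1$, and put $f_*=f(T,\nu)-X(0)\nu^2/(4\pi)$. Then
\[
\lim_{n\to\infty}\limsup_{M\to\infty}\Big|\frac{F(n,M)}M-f_*\Big|
=\lim_{n\to\infty}\limsup_{M\to\infty}\Big|\frac{F^{\HF}(n,M)}M-f_*\Big|=0 .
\]
\end{theo}

To describe the states we need coherent states. For $z\in\T$ let $\zeta_z\in\h$ be the vector, unique up to a phase, with $|\langle\zeta_z,\psi\rangle|=|\psi(z)|$ for all $\psi\in\h$. Then $e_n\otimes\zeta_z$ describes a cyclotron orbit centred at $z$. With $a(\cdot)$ the annihilation operator, put
\begin{align*}
\rho^{(k)}_\Gamma(z_1,\dots,z_k)&=\Tr\big[\Gamma\,a^*(\zeta_{z_1})\cdots a^*(\zeta_{z_k})\,a(\zeta_{z_k})\cdots a(\zeta_{z_1})\big],\\
m^{(k)}_\Gamma(y_1,\dots,y_k)&=\frac{(2\pi)^k}{L^2}\int_\T\rho^{(k)}_\Gamma(z+Ry_1,\dots,z+Ry_k)\dd z .
\end{align*}
Thus $m^{(k)}_\Gamma$ is the Husimi function on the scale $R$, seen from a random origin. The guiding centre structure factor is $I_\Gamma(q)=M^{-1}\Tr\Gamma\hat\rho_q\hat\rho_q^{\,*}$, where $\hat\rho_q=\sum_i\tau_q^{(i)}$.

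\begin{theo}[Convergence of states]\label{thm:states}
There are numbers $M_*(n)$ with the following property. Suppose that $M_n\ge M_*(n)$ and that the states $\Gamma_n$ satisfy $\cG(\Gamma_n)=F(n,M_n)+o(M_n)$. Then there is a minimizer $\rP\in\mathcal P_\nu$ of $\cF_T$ such that, along a subsequence,
\begin{equation}\label{eq:mconv}
m^{(k)}_{\Gamma_n}\rightharpoonup\int_{\mathcal S}\mu^{\otimes k}\dd\rP(\mu)\quad\text{weak-$*$ in }L^\infty(\R^{2k}),\text{ for all }k\geq1,
\end{equation}
and
\begin{equation}\label{eq:Iconv}
\frac1{M_n}\sum_{q\in\T^*\setminus\{0\}}\varphi(Rq)\,I_{\Gamma_n}(q)\longrightarrow\int\varphi\dd\Sigma_\rP\quad\text{for all }\varphi\in C_c(\R^2).
\end{equation}
\end{theo}

\begin{theo}[Charge density waves]\label{thm:cdw}
The number $K_*=-\min K$ is positive. There is a critical temperature $T_c(\nu)$ with
\[
\nu(1-\nu)K_*\le T_c(\nu)\le K_*/4,
\]
the first inequality being strict unless $\nu=1/2$, such that the following holds.
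\begin{enumerate}
\item If $T>T_c(\nu)$, the constant profile $\nu$ is the only minimizer of $\cF_T$.
\item If $0\le T<T_c(\nu)$, every minimizer has $\Sigma_\rP(\R^2\setminus\{0\})>0$. Moreover, there is $c>0$ such that for all large $n$ and all $M\ge M_*(n)$, every equilibrium state $\Gamma$ satisfies
\[
I_\Gamma(q)\ge cn\quad\text{for some $q\in\T^*$ with }c\le R|q|\le1/c .
\]
\item In case \textup{(A)} and for $T=0$, every minimizer is concentrated on profiles taking only the values $0$ and $1$.
\end{enumerate}
\end{theo}

By (2), a liquid whose structure factor is bounded uniformly in the volume and in $n$ cannot be a ground state in a high Landau level. By (3), hard-core ground states consist asymptotically of completely filled and completely empty domains.

\begin{theo}[Stripes at half filling]\label{thm:stripes}
Let $\nu=1/2$, so that $T_c=K_*/4$, and assume that $K$ attains its minimum on a single circle $|p|=p_*$. As $\theta=1-T/T_c$ decreases to zero,
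\[
f(T,\tfrac12)=-T\log2-\tfrac12T_c\,\theta^2+o(\theta^2),
\]
and any minimizers $\rP_T$ satisfy, for every $r>0$,
\[
\int_{\mathcal S}\ \inf_{|\omega|=1,\,\alpha\in\R}\int_{|x|<r}\Big|\frac{\mu(x)-1/2}{\sqrt\theta}-\cos(p_*\omega\cdot x+\alpha)\Big|^2\dd x\dd\rP_T(\mu)\longrightarrow0 .
\]
The assumption holds in case \textup{(A)}, where $p_*\approx2.17$ is the first positive root of $2pJ_0(p)=J_1(p)$. It holds in case \textup{(C)} for all small $\kappa$, and $p_*$ tends to the first zero $j_{0,1}\approx2.40$ of $J_0$ as $\kappa\to0$.
\end{theo}

The value $2.4/R$ is the wave number predicted in \cite{KFS}. No periodicity is imposed on the profiles that compete with the stripes.

\begin{rem}[What is not proved]
The order established here is order on arbitrarily large multiples of $R$, as $n\to\infty$. We do not prove long-range order at fixed $n$. We do not decide between stripes and bubbles far below $T_c$. Theorem~\ref{thm:states} reduces that question to the classical functional. The unscreened Coulomb potential has a different scaling and is not covered, and the projected model \eqref{eq:H} is taken as given.
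\end{rem}

\subsubsection*{Organization of the paper}
Section~\ref{sec:prelim} contains the comparison with a slowly varying potential and the reduction of the classical problem to periodic profiles. Trial states are built in Section~\ref{sec:upper}. The limiting measures and the entropy bound are the subject of Section~\ref{sec:measures}, and they lead to Theorems~\ref{thm:energy} and~\ref{thm:states} in Section~\ref{sec:lower}. Theorems~\ref{thm:cdw} and~\ref{thm:stripes} are proved in Section~\ref{sec:cdw}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary observations}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Coherent states}
For bounded $g$ on $\T$, let $\Op(g)=\int g(z)|\zeta_z\rangle\langle\zeta_z|\dd z$. This is the compression to $\h$ of multiplication by $g$, so $\Op(1)=1$ and $\Op(e^{iq\cdot x})=\Phi_0(q)\tau_q$. Taking traces and using \eqref{eq:tau}, we find
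\begin{equation}\label{eq:B}
B(z):=\|\zeta_z\|^2=\frac1{2\pi}\big(1+O(e^{-L^2/4})\big),\qquad
\iint|\langle\zeta_x,\zeta_z\rangle|^2e^{iq\cdot(x-z)}\dd x\dd z=Me^{-|q|^2/2}.
\end{equation}
Put $\tilde g(z)=\langle\zeta_z,\Op(g)\zeta_z\rangle/B(z)$. For convex $G$, Jensen's inequality gives the Berezin-Lieb inequalities
\begin{equation}\label{eq:BL}
\int_\T G(\tilde g)B\le\tr G(\Op(g))\le\int_\T G(g)B .
\end{equation}

\subsection{Form factors and pseudopotentials}
The functions $\psi_m(q)=\Phi_m(\sqrt2\,q)$ are the radial eigenfunctions of the planar harmonic oscillator. They satisfy $\int\psi_m\psi_{m'}=\pi\delta_{mm'}$ and $\hat\psi_m=2\pi(-1)^m\psi_m$. A radial Schwartz function has the expansion
\[
v=4\pi\sum_{m\ge0}v^{(m)}\psi_m,\qquad v^{(m)}=(2\pi)^{-2}\int v\psi_m,
\]
which converges in the Schwartz space. The $v^{(m)}$ are Haldane's pseudopotentials \cite{Hal83}.

Let $a_1^*,a_2^*$ be the creation operators of two cyclotron oscillators and $a_\pm^*=(a_1^*\pm a_2^*)/\sqrt2$. The operator $D(q)\otimes D(-q)$ acts as $D(\sqrt2\,q)$ on the mode $a_-$ and trivially on $a_+$. Its expectation in a state with $m$ quanta of $a_-$ is thus $\psi_m(q)$. Expanding $(a_1^*a_2^*)^n=2^{-n}(a_+^{*2}-a_-^{*2})^n$, we obtain the classical identity
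\begin{equation}\label{eq:howell}
\Phi_n^2=\sum_jc_j\psi_j,\qquad c_j=4^{-n}\binom j{j/2}\binom{2n-j}{n-j/2}\ \text{ for even }j\in[0,2n],
\end{equation}
with $c_j=0$ for all other $j$. The product $\psi_j\psi_m$ is the Fourier transform of the density $\varrho_{j,m}=\varrho_{m,j}$ of the planar Landau state with level index $j$, guiding centre index $m$ and magnetic length $\sqrt2$. For $l\ge0$ this density is
\begin{equation}\label{eq:rho}
\varrho_{j,j+l}(x)=\frac1{4\pi}\frac{j!}{(j+l)!}\,t^le^{-t}\cL_j^l(t)^2,\qquad t=|x|^2/4 .
\end{equation}
We will use the Mehler-Heine formula \cite[Theorem 8.1.3]{Sze}. It states that for fixed $l\geq0$, locally uniformly in $z$,
\begin{equation}\label{eq:MH}
j^{-l}\cL_j^l(z/j)\longrightarrow z^{-l/2}J_l(2\sqrt z)\qquad(j\to\infty).
\end{equation}

\begin{lem}\label{lem:form}
As $n\to\infty$ the following holds.
\begin{enumerate}
\item If $0\ne p_n\to p$, then $\Phi_n(p_n/R)\to J_0(|p|)$ and $b_n(p_n/R)\to b(p)\in[0,\infty]$.
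\item $\int b_n\Phi_n^2\to0$.
\item $(2\pi)^{-1}\int v_n(q)\cos(q\wedge p/R)\dd q\to X(p)$ for every $p\in\R^2$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (C), with $t=|q|/R$ and $J_0=J_0(R|q|)$,
\[
b_n(q)=\frac{\pi\kappa^2J_0^2}{(t+\kappa)(t+\kappa(1-J_0^2))}\le b(Rq).
\]
This formula and \eqref{eq:MH} give (1).

Only even indices occur in \eqref{eq:howell}, so the Fourier transform of $\Phi_n^2$ is $2\pi\Phi_n^2$. In particular $\int\Phi_n^2=2\pi$. The region $|q|\ge A/R$ therefore contributes at most $2\pi\sup_{|p|\ge A}b(p)$ to the integral in (2), which is small for large $A$. For $|q|\le A/R$ we have $1-J_0^2\ge c_AR^2|q|^2$, whence $b_n\le\hat V_n\le C_AR^{-1/2}|q|^{-3/2}$. Since $|\Phi_n|\le1$, this region contributes $O(R^{-1})$. This proves (2).

Let $\varsigma_n$ be the law of $q/R$ under $\Phi_n(q)^2\dd q/(2\pi)$. Its characteristic function is $\Phi_n(p/R)^2$, so $\varsigma_n\to\varsigma$ weakly by (1). Since $\Phi_n(p/R)^2=1-|p|^2/2+O(|p|^4)$, the second moment of $\varsigma_n$ equals $2$, which is that of $\varsigma$. Hence the convergence extends to continuous functions of quadratic growth. Together with (2), this gives (3).
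\end{proof}

\begin{lem}[Positivity]\label{lem:pos}
\begin{enumerate}
\item If $v\ge0$, then $H[v]\ge-\frac N{2L^2}\sum_{q}v(q)$.
\item If $v$ is a radial Schwartz function and $v^{(m)}\ge0$ for all odd $m$, then $H[v]\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from
\begin{equation}\label{eq:square}
\sum_{i\ne j}\tau_q^{(i)}\tau_{-q}^{(j)}=\hat\rho_q\hat\rho_q^{\,*}-N .
\end{equation}
For (2) it suffices to take $N=2$. Let $\chi_m$ be the normalized state with $m$ quanta of $a_-$ and none of $a_+$. For $\phi\in\bigwedge^2\h$ consider the smooth two-particle wave function $\Psi=\chi_m\otimes\phi$. Fourier inversion on $\T$ gives
\[
\langle\phi,H[\psi_m]\phi\rangle=\frac1{L^2}\sum_q\langle\Psi,e^{iq\cdot(x_1-x_2)}\Psi\rangle=\int_\T|\Psi(x,x)|^2\dd x\ge0 .
\]
If $m$ is even, then $\chi_m$ is symmetric, so $\Psi$ is antisymmetric and the integral vanishes. It remains to sum over $m$.
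\end{proof}

The next result is the basis of the lower bound. The operator on its right side describes electrons in the lowest level with the weak, slowly varying potential $R^{-2}u(x/R)$.

\begin{prop}[Comparison with a Kac potential]\label{prop:kac}
We have $H[\hat w(\cdot/R)\Phi_n^2]\ge0$. For every $\eps>0$ there are a radial Schwartz function $u$ with $\|u-U\|_1\le\eps$ and a number $n_0$ such that
\[
H[\hat w(\cdot/R)\Phi_n^2]\ \ge\ H[\hat u(R\,\cdot)\Phi_0^2]
\]
for all $n\ge n_0$ and all $M$ and $N$.
\end{prop}

\begin{proof}
In cases (B) and (C) the left side is the compression of multiplication by a non-negative periodized potential. It is thus non-negative and increasing in $w$. Replacing $w$ by $w\mathbf 1_{|x|<r}$ changes $U$ by at most $2\int_{|x|\ge r}w$ in $L^1$. We may therefore assume that $w$ has compact support. Then $v=\hat w(\cdot/R)\Phi_n^2$ is a Schwartz function in all cases.

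We claim that $v^{(m)}\ge0$ for odd $m$, and that
\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}R^2v^{(m_n)}\ge U(\rho)\qquad\text{if $m_n$ is odd and }2\sqrt{m_n}/R\to\rho\in(0,2),
\end{equation}
where radial functions are written as functions of the radius. For fixed odd $l\in\Z$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
R^2c_{m_n+l}\longrightarrow\frac8{\pi\rho\sqrt{4-\rho^2}} .
\end{equation}
In cases (B) and (C), \eqref{eq:howell} yields
\[
v^{(m)}=\sum_{l\ \mathrm{odd}}c_{m+l}\int w(y)\,\varrho_{m+l,m}(y/R)\dd y\qquad(m\text{ odd}),
\]
a sum of non-negative terms. By \eqref{eq:rho} and \eqref{eq:MH}, $\varrho_{m_n+l,m_n}(y/R)\to(4\pi)^{-1}J_l(\rho|y|/2)^2$. Since $\sum_{l\ \mathrm{odd}}J_l(t)^2=\frac12(1-J_0(2t))$, Fatou's lemma gives
\[
\liminf_{n\to\infty}R^2v^{(m_n)}\ge\frac1{\pi^2\rho\sqrt{4-\rho^2}}\int w(y)\big(1-J_0(\rho|y|)\big)\dd y=U(\rho).
\]
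In case (A) we have $R^2v^{(m)}=\sum_jc_j\,\Delta\varrho_{j,m}(0)$. For odd $m$ only $j=m\pm1$ contribute, and \eqref{eq:rho} gives
\[
R^2v^{(m)}=\frac1{4\pi}\big(m\,c_{m-1}+(m+1)c_{m+1}\big)\ge0 .
\]
By \eqref{eq:stirling} this tends to $U(\rho)$. The claim is proved, and Lemma~\ref{lem:pos} now shows $H[v]\ge0$ also in case (A).

Choose a smooth radial $u_0$, compactly supported in $0<|y|<2$, with $0\le u_0\le U$ and $\|U-u_0\|_1\le\eps/2$. Put $u=u_0-\frac\eps{2\pi}e^{-|y|^2}$. By \eqref{eq:rho} with $j=0$, the $m$'th pseudopotential of $\hat u(R\,\cdot)\Phi_0^2$ is $R^{-2}\,\E\,u(2\sqrt{G_m}/R)$, where $G_m$ has density $t^me^{-t}/m!$ on $(0,\infty)$. By Lemma~\ref{lem:pos} it is enough to show that, for large $n$,
\begin{equation}\label{eq:compare}
\E\,u(2\sqrt{G_m}/R)\le R^2v^{(m)}\qquad\text{for all odd }m .
\end{equation}
Suppose that this fails along a sequence $m=m_n$. We may assume $2\sqrt{m_n}/R\to\rho\in[0,\infty]$. If $\rho<\infty$, the left side tends to $u(\rho)<u_0(\rho)$. The lower limit of the right side is at least $u_0(\rho)$, by the claim, so we have a contradiction. If $\rho=\infty$, we use $u_0\le Ce^{-2|y|^2}$ to bound the left side by
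\[
C(1+8/R^2)^{-m-1}-\tfrac\eps{2\pi}(1+4/R^2)^{-m-1}.
\]
This is negative when $m/R^2$ is large, which is again a contradiction.
\end{proof}

For fixed $n$, the sums $L^{-2}\sum_{q}b_n(q)\Phi_n(q)^2$ are convergent Riemann sums, because $b_n(q)\le C_n/|q|$. By Lemma~\ref{lem:form} we can thus fix numbers $M_0(n)$ such that
\begin{equation}\label{eq:M0}
L/R\to\infty\quad\text{and}\quad\frac1{L^2}\sum_qb_n(q)\Phi_n(q)^2\to0\qquad\text{as $n\to\infty$, uniformly in }M\ge M_0(n).
\end{equation}
We split the Hamiltonian as
\begin{equation}\label{eq:split}
H_n=H[\hat w(\cdot/R)\Phi_n^2]+H[b_n\Phi_n^2]-\frac{N(N-1)}{2L^2}\,\hat w(0).
\end{equation}
The last two results show that, for large $n$ and $M\ge M_0(n)$,
\begin{equation}\label{eq:stab}
H_n\ge-CM\qquad\text{for every particle number }N\le M,
\end{equation}
with $C$ independent of $n$ and $M$.

\subsection{Periodic profiles}

\begin{lem}\label{lem:periodic}
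The infimum $f(T,\nu)$ does not change if it is restricted to trigonometric polynomials with mean $\nu$ and values in $(0,1)$ which are $\ell\Z^2$-periodic for some $\ell>0$.
\end{lem}

\begin{proof}
Let $f^{\mathrm{per}}[K]$ be the infimum over all profiles of mean $\nu$ with a square period lattice. Taking Fej\'er means, and then a convex combination with the constant $\nu$, we see that it equals the restricted infimum in the statement. We must show that $f^{\mathrm{per}}[K]\le\cF_T(\rP)$ for all $\rP\in\mathcal P_\nu$.

By \eqref{eq:U} we can write $K=\alpha|p|^{-2}+K_0$, where $K_0$ is continuous and vanishes at infinity, $\alpha=1$ in case (C) and $\alpha=0$ otherwise. The functional is Lipschitz in $T$, and in $K_0$ for the uniform norm, uniformly in $\rP$. So we may assume that $T>0$ and that $K_0=\hat k$ for a real, even Schwartz function $k$. For $\delta>0$ let $K^\delta=\alpha(|p|^2+\delta^2)^{-1}+K_0\le K$. This is the Fourier transform of a function $k^\delta\in L^1$.

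\emph{Step 1: $f^{\mathrm{per}}[K^\delta]\le\cF_T(\rP)$.} Restrict $d^2$ independent samples of $\rP$ to a square of side $\ell$. Tile a square of side $d\ell$ with them and extend periodically to a profile $\mu'$. Since $k^\delta\in L^1$, pairs of points in different tiles contribute $o(1)$ to the energy as $\ell\to\infty$, uniformly in $d$. Hence the expectation of
\[
\tfrac12\av{(\mu'-\nu)\,k^\delta*(\mu'-\nu)}+T\av{s(\mu')}
\]
is at most $\cF_T(\rP)+o(1)$. The mean $\nu'$ of $\mu'$ has expectation $\nu$ and variance at most $d^{-2}$. Multiplying either $\mu'$ or $1-\mu'$ by a constant in $[0,1]$ restores the mean $\nu$, and changes $\mu'$ by at most $C|\nu'-\nu|$ pointwise. Now let $d\to\infty$ and then $\ell\to\infty$. This finishes the proof if $\alpha=0$.

\emph{Step 2: $f^{\mathrm{per}}[K]\le f^{\mathrm{per}}[K^\delta]+o(1)$ as $\delta\to0$, if $\alpha=1$.} Fix a period. Among profiles with this period and mean $\nu$, the functional with kernel $K^\delta$ has a minimizer $\mu$, since its quadratic part is weakly continuous and $s$ is convex. Put $\phi=(-\Delta+\delta^2)^{-1}(\mu-\nu)$, which has mean zero. As $T>0$, the Euler-Lagrange equation reads
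\[
Ts'(\mu)+\phi+k*(\mu-\nu)=\text{const}.
\]
By elliptic regularity $\mu$ is Lipschitz and $\phi\in C^2$. At a maximum point of $\phi$ we have $\mu-\nu=-\Delta\phi+\delta^2\phi\ge0$, and at a minimum point $\mu-\nu\le0$. Since $s'$ is increasing, the equation gives $\max\phi-\min\phi\le2\|k\|_1$. Hence $\|\phi\|_\infty\le2\|k\|_1$, whatever the period.

For small $\delta$ and a suitable $\eta=O(\delta^2)$, the function
\[
\mu'=\nu+(1-\eta)(\mu-\nu-\delta^2\phi)=\nu-(1-\eta)\Delta\phi
\]
is therefore a profile of mean $\nu$, with $\|\mu'-\mu\|_\infty=O(\delta^2)$. Moreover,
\[
\sum_{p\ne0}\frac{|\mu'_p|^2}{|p|^2}\le\sum_{p\ne0}|p|^2|\phi_p|^2\le\sum_{p\ne0}\frac{|\mu_p|^2}{|p|^2+\delta^2}.
\]
The other terms of the functional change by $o(1)$, uniformly in the period.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Upper energy bounds}\label{sec:upper}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

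\begin{prop}\label{prop:upper}
Both $\limsup_n\limsup_MF(n,M)/M$ and $\limsup_n\limsup_MF^{\HF}(n,M)/M$ are at most $f_*$.
\end{prop}

We first pass from a one-body density matrix to a state with a fixed number of particles.

\begin{lem}\label{lem:sector}
Let $n$ be large, $M\ge M_0(n)$, and let $0\le\gamma\le1$ satisfy $\cG^{\HF}(\gamma)\le AM$. Then there are an integer $N'$ with $|N'-\tr\gamma|\le M^{2/3}$ and an $N'$-particle state $\Gamma$ with
\[
\cG(\Gamma)\le\cG^{\HF}(\gamma)+CM^{2/3},
\]
where $C$ may depend on $A$ and $T$ but not on $n$ or $M$.
\end{lem}

\begin{proof}
The quasi-free state on Fock space with one-body density matrix $\gamma$ has free energy $\cG^{\HF}(\gamma)$. Write it as $\bigoplus_{N'}\lambda_{N'}\Gamma_{N'}$ with normalized $N'$-particle states $\Gamma_{N'}$. Then
\[
\sum_{N'}\lambda_{N'}\cG(\Gamma_{N'})\le\cG^{\HF}(\gamma)+T\log(M+1).
\]
By \eqref{eq:stab} and $S\le M\log2$, each $\cG(\Gamma_{N'})$ is at least $-CM$. The particle number has variance $\tr\gamma(1-\gamma)\le M$. So the sectors with $|N'-\tr\gamma|>M^{2/3}$ have total weight at most $M^{-1/3}$, and one of the remaining sectors satisfies the bound.
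\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $\mu=\sum_p\mu_pe^{ip\cdot x}$ be a trigonometric polynomial as in Lemma~\ref{lem:periodic}, with period $\ell$. Fix $n$. Choose $\lambda_M\to1$ such that $\lambda_ML/(R\ell)$ is an integer, and let $\eps_M\to0$ be any sequence. Put $q_p=\lambda_Mp/R\in\T^*$ and
\[
\gamma=\Op\big(\mu(\lambda_M\,\cdot/R)+\eps_M\big)=\eps_M+\sum_p\mu_p\Phi_0(q_p)\tau_{q_p}.
\]
For large $M$ we have $0\le\gamma\le1$ and $\tr\gamma=(\nu+\eps_M)M$.

By \eqref{eq:tau}, $\tr\tau_{-q}\gamma$ vanishes unless $q\in q_p+L\Z^2$ for some $p$, and it equals $M\mu_p\Phi_0(q_p)$ at $q=q_p\ne0$. The other points of $q_p+L\Z^2$ are negligible as $M\to\infty$, by the Gaussian decay of $v_n$. Also,
\[
\frac1M\tr\gamma\tau_q\gamma\tau_{-q}=\sum_p|\mu_p|^2\Phi_0(q_p)^2\cos(q\wedge q_p)+O(\eps_M),
\]
uniformly in $q$. We bound $\tr s(\gamma)$ by \eqref{eq:BL} and \eqref{eq:B}, and pass from Riemann sums to integrals. This gives
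\begin{multline*}
\limsup_{M\to\infty}\frac{\cG^{\HF}(\gamma)}M\le T\av{s(\mu)}\\
+\frac1{4\pi}\sum_p|\mu_p|^2\Phi_0(p/R)^2\Big(v_n(p/R)-\frac1{2\pi}\int v_n(q)\cos(q\wedge p/R)\dd q\Big).
\end{multline*}
Recall that $v_n(0)=0$. By Lemma~\ref{lem:form} and \eqref{eq:K}, the right side tends to $\cF_T(\mu)-X(0)\nu^2/(4\pi)$ as $n\to\infty$. Choosing $\eps_M$ so that $\tr\gamma=N$, and then optimizing over $\mu$, proves the bound on $F^{\HF}$.

For $F$ we choose $\tr\gamma=N+M^{2/3}$ instead. Lemma~\ref{lem:sector} provides a state $\Gamma$ with $N\le N'\le N+2M^{2/3}$ particles. Its energy is $O(M)$, by \eqref{eq:stab} and the bound on $\cG(\Gamma)$. Tracing out $N'-N$ particles multiplies the energy by $N(N-1)/(N'(N'-1))=1+o(1)$. By subadditivity, it lowers the entropy by at most $(N'-N)\log M=o(M)$. Hence $F(n,M)\le\cG^{\HF}(\gamma)+o(M)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
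\section{Semi-classical measures}\label{sec:measures}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section $n\to\infty$ along some sequence, $M=M_n\ge M_0(n)$, and $\Gamma_n$ is an arbitrary $N_n$-particle state with $N_n/M_n\to\nu$.

\subsection{Limiting measures}
The diagonal of the integral kernel of $\Gamma_n$ on $\bigwedge^{N_n}\h$ is a probability density on $\T^{N_n}$, and its correlation functions are the $\rho^{(k)}_{\Gamma_n}$. The Pauli principle, in the form $\|a(\zeta_z)\|^2=B(z)$, together with \eqref{eq:B} gives for each $k$
\begin{equation}\label{eq:pauli}
0\le m^{(k)}_{\Gamma_n}\le1+o(1).
\end{equation}
Draw $(x_1,\dots,x_{N_n})$ from this density, and independently draw $z$ uniformly from $\T$. We obtain a stationary random measure on $\R^2$,
\[
\xi_n=\frac{2\pi}{R^2}\sum_{i}\sum_{\lambda\in L\Z^2}\delta_{(x_i-z+\lambda)/R}.
\]
The following is an infinite volume version of the de Finetti theorem in \cite{FLS,FM}. As in \cite{DF}, it is proved by comparing sampling with and without replacement.

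\begin{lem}[de Finetti]\label{lem:finetti}
There is $\rP\in\mathcal P_\nu$ such that, along a subsequence, $\xi_n$ converges in law to $\mu(y)\dd y$ with $\mu$ distributed according to $\rP$, and \eqref{eq:mconv} holds.
\end{lem}

\begin{proof}
Let $\varphi_1,\dots,\varphi_k$ be bounded with compact support. As $L/R\to\infty$, each particle appears at most once in their supports when $n$ is large. In the expansion of $\prod_i\xi_n(\varphi_i)$, the terms with a repeated particle carry an extra factor $2\pi/R^2$. By \eqref{eq:pauli},
\begin{equation}\label{eq:moments}
\E\prod_{i=1}^k\xi_n(\varphi_i)=\int m^{(k)}_{\Gamma_n}\,\varphi_1\otimes\dots\otimes\varphi_k+O(R^{-2}).
\end{equation}
So the laws of $\xi_n$ are tight for the vague topology, and all moments are bounded. Let $\xi$ be a limit in law along a subsequence. For $0\le\varphi\in C_c(\R^2)$ we get $\E\,\xi(\varphi)^k\le(\int\varphi)^k$ for every $k$. Letting $k\to\infty$ shows that $\xi(\varphi)\le\int\varphi$ almost surely. Using a countable family of $\varphi$, we conclude that $\xi=\mu\dd y$ with $\mu\in\mathcal S$. The law $\rP$ of $\mu$ is translation invariant, and $\av\mu=\nu$ because $m^{(1)}_{\Gamma_n}=N_n/M_n$. Finally, \eqref{eq:mconv} follows from \eqref{eq:moments} and \eqref{eq:pauli}, since products of functions in $C_c(\R^2)$ span a dense subspace of $L^1(\R^{2k})$.
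\end{proof}

We pass to this subsequence for the rest of the section.

\begin{lem}[Slowly varying interactions]\label{lem:slow}
For every real, even Schwartz function $\varphi$,
\[
\frac1{M_n}\Tr\Gamma_nH[\varphi(R\,\cdot)\Phi_0^2]\longrightarrow\frac1{4\pi}\Big(\varphi(0)\nu^2+\int\varphi\dd\Sigma_\rP\Big).
\]
Moreover, \eqref{eq:Iconv} holds.
\end{lem}

\begin{proof}
Write $\varphi=\hat u$. The operator is the compression to $\bigwedge^{N_n}\h$ of the periodized pair potential $R^{-2}u(x/R)$. So the left side equals $(4\pi)^{-1}\int u(y)\,m^{(2)}_{\Gamma_n}(0,y)\dd y$. As $m^{(2)}_{\Gamma_n}$ is translation invariant, \eqref{eq:mconv} shows that this tends to $(4\pi)^{-1}\int u(y)\av{\mu\,\mu(\cdot+y)}\dd y$, which is the right side.

If $\varphi$ also has compact support, then \eqref{eq:square} gives
\[
\frac1{M_n}\sum_{q\ne0}\varphi(Rq)\Phi_0(q)^2I_{\Gamma_n}(q)=\frac{4\pi}{M_n}\Tr\Gamma_nH[\varphi(R\,\cdot)\Phi_0^2]-\varphi(0)\frac{N_n^2}{M_n^2}+O(R^{-2}).
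\]
The function $I_{\Gamma_n}$ is even and non-negative, and $\Phi_0(p/R)\to1$ locally uniformly. Thus \eqref{eq:Iconv} follows by approximation.
\end{proof}

\subsection{Entropy}

\begin{lem}\label{lem:entropy}
We have $\limsup_nS(\Gamma_n)/M_n\le-\av{s(\mu)}$.
\end{lem}

\begin{proof}
Fix $h,A>0$. Choose $h_n\to h$ such that $\T$ can be tiled by $d$ squares $Q$ of side $h_nR$. Each square has area $2\pi M/d$, and $d=o(M)$. For a list $\mathbf N=(N_Q)$ of occupation numbers, let $E_{\mathbf N}$ be the compression to $\bigwedge^{N_n}\h$ of the indicator of the configurations with $N_Q$ points in each $Q$. These operators are non-negative and sum to the identity. Put $\pi_{\mathbf N}=\Tr\Gamma_nE_{\mathbf N}$. The relative entropy of $\Gamma_n$ with respect to the identity decreases under this measurement \cite{Lin}, so
\begin{equation}\label{eq:obs}
S(\Gamma_n)\le-\sum_{\mathbf N}\pi_{\mathbf N}\log\pi_{\mathbf N}+\sum_{\mathbf N}\pi_{\mathbf N}\log\Tr E_{\mathbf N}.
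\end{equation}
There are at most $\binom{M+d}{d}=e^{o(M)}$ lists, so the first sum is $o(M)$.

Let $|t_Q|\le A$, and let $g$ equal $e^{t_Q}$ on $Q$. The operator $\sum_{\mathbf N}e^{\sum_Qt_QN_Q}E_{\mathbf N}$ is the restriction of $\Op(g)^{\otimes N_n}$ to antisymmetric functions, and its trace is at most $\det(1+\Op(g))$. By \eqref{eq:BL},
\[
\log\det(1+\Op(g))\le\int B\log(1+\tilde g)\le\int B\log(1+g)+\iint|\langle\zeta_x,\zeta_z\rangle|^2|g(x)-g(z)|\dd x\dd z .
\]
Consider the probability measure $M^{-1}|\langle\zeta_x,\zeta_z\rangle|^2\dd x\dd z$. By \eqref{eq:B}, under it $z$ is asymptotically uniform and $x-z$ is a periodized standard Gaussian. So $x$ and $z$ lie in different squares with probability $o(1)$. The last integral is therefore $o(M)$, uniformly in the $t_Q$ and in the position of the grid. Optimizing over the $t_Q$, we obtain
\[
\log\Tr E_{\mathbf N}\le-\frac Md\sum_Qs_A\Big(\frac{N_Qd}M\Big)+o(M),\qquad s_A(x)=\max_{|t|\le A}\big(tx-\log(1+e^t)\big).
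\]
We insert this in \eqref{eq:obs} and average over translations of the grid. The result is
\[
\frac{S(\Gamma_n)}{M_n}\le-\E\,s_A\big(h_n^{-2}\xi_n([0,h_n]^2)\big)+o(1).
\]
The function $s_A$ is Lipschitz. By Lemma~\ref{lem:finetti} and \eqref{eq:moments}, the right side tends to $-\int s_A\big(h^{-2}\int_{[0,h]^2}\mu\big)\dd\rP(\mu)$. As $h\to0$, this tends to $-\av{s_A(\mu)}$, by translation invariance and Lebesgue's differentiation theorem. Finally, $s_A$ increases to $s$ on $[0,1]$ as $A\to\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lower energy bounds}\label{sec:lower}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{prop}\label{prop:lower}
Let $\Gamma_n$ be as in Section~\ref{sec:measures}. Along the subsequence of Lemma~\ref{lem:finetti},
\[
\liminf_{n\to\infty}\frac{\cG(\Gamma_n)}{M_n}\ge\cF_T(\rP)-\frac{X(0)\nu^2}{4\pi}\ge f_* .
\]
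\end{prop}

\begin{proof}
We estimate the terms of \eqref{eq:split}. The function $\hat u$ from Proposition~\ref{prop:kac} tends uniformly to $\hat U$ as $\eps\to0$. So Lemma~\ref{lem:slow} gives
\[
\liminf_{n\to\infty}\frac1{M_n}\Tr\Gamma_nH[\hat w(\cdot/R)\Phi_n^2]\ge\frac1{4\pi}\Big(\hat U(0)\nu^2+\int\hat U\dd\Sigma_\rP\Big).
\]
The constant in \eqref{eq:split} contributes $-\hat w(0)\nu^2/(4\pi)$, and $\hat U(0)-\hat w(0)=-X(0)$.

In case (C), let $0\le\chi\in C_c^\infty(\R^2)$ be radial, with $\chi<bJ_0^2$ on the support of $\chi$. By Lemma~\ref{lem:form}(1) and compactness, for large $n$ we have
\[
0\le b_n(q)\Phi_n(q)^2-\chi(Rq)\Phi_0(q)^2\le b_n(q)\Phi_n(q)^2\qquad\text{for all }q\ne0 .
\]
Lemma~\ref{lem:pos}(1) and \eqref{eq:M0} now yield
\[
H[b_n\Phi_n^2]\ge H[\chi(R\,\cdot)\Phi_0^2]-\frac{N_n(N_n-1)}{2L^2}\chi(0)-o(M_n).
\]
By Lemma~\ref{lem:slow}, the lower limit of $M_n^{-1}\Tr\Gamma_nH[b_n\Phi_n^2]$ is at least $(4\pi)^{-1}\int\chi\dd\Sigma_\rP$. We let $\chi$ tend pointwise to $bJ_0^2$ and apply Fatou's lemma. Adding the terms, and using \eqref{eq:U} and Lemma~\ref{lem:entropy}, proves the proposition.
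\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:energy} and~\ref{thm:states}]
The upper bounds are in Proposition~\ref{prop:upper}. Suppose that the lower bound fails for $F$. Then there are $\eps>0$, a sequence $n\to\infty$ and numbers $M_n\ge M_0(n)$ with $F(n,M_n)\le(f_*-\eps)M_n$. This contradicts Proposition~\ref{prop:lower}, applied to equilibrium states. If the lower bound fails for $F^{\HF}$, we apply Lemma~\ref{lem:sector} to Hartree-Fock minimizers. This gives states with $N_n/M_n\to\nu$ that contradict the same proposition. Theorem~\ref{thm:energy} is proved.

Now choose $M_*(n)\ge M_0(n)$ such that $F(n,M)/M\to f_*$ as $n\to\infty$, uniformly in $M\ge M_*(n)$. For states as in Theorem~\ref{thm:states}, Proposition~\ref{prop:lower} gives $\cF_T(\rP)\le f(T,\nu)$, so $\rP$ is a minimizer. In particular, minimizers exist. The limits \eqref{eq:mconv} and \eqref{eq:Iconv} were shown in Lemmas~\ref{lem:finetti} and~\ref{lem:slow}.
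\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Charge density waves}\label{sec:cdw}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The phase transition}

\begin{proof}[Proof of Theorem~\ref{thm:cdw}]
By \eqref{eq:K}, $X=w*J_0(|\cdot|)^2$. In cases (B) and (C) this is positive everywhere, so $K$ is negative at the zeros of $J_0$. This is the mechanism found in \cite{KFS}. In case (A), $X=\Delta J_0^2=2(J_1^2-J_0^2)$, so
\begin{equation}\label{eq:KA}
\pi K=J_0^2-J_1^2,
\end{equation}
which is also negative at the zeros of $J_0$. Thus $K_*>0$, and the minimum of $K$ is attained at some radius $p_*>0$.

Let $d_\nu(t)=s(t)-s(\nu)-s'(\nu)(t-\nu)$. Since $s''\ge4$, we have $d_\nu(t)\ge2(t-\nu)^2$, and
\begin{equation}\label{eq:excess}
\cF_T(\rP)-Ts(\nu)=\frac12\int K\dd\Sigma_\rP+T\av{d_\nu(\mu)}\ge\Big(2T-\frac{K_*}2\Big)\av{(\mu-\nu)^2}.
\end{equation}
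Define $T_c(\nu)=\sup\{T:f(T,\nu)<Ts(\nu)\}$. Then $T_c(\nu)\le K_*/4$. For the lower bound take $\mu=\nu+a\sum_{i=1}^3\cos(p_i\cdot x)$, with $|p_i|=p_*$ and $p_1+p_2+p_3=0$. The left side of \eqref{eq:excess} becomes
\[
\frac34\Big(\frac T{\nu(1-\nu)}-K_*\Big)a^2+\frac T4s'''(\nu)a^3+O(a^4).
\]
For $T<\nu(1-\nu)K_*$ this is negative when $a\neq0$ is small. If $\nu\ne1/2$, then $s'''(\nu)\ne0$. So for a suitable $a$ it is negative at $T=\nu(1-\nu)K_*$, and hence slightly above.

Unless $\mu\equiv\nu$ almost surely, the left side of \eqref{eq:excess} is strictly increasing in $T$. If such a $\rP$ were a minimizer at some $T>T_c(\nu)$, this quantity would be negative at all lower temperatures. That contradicts the definition of $T_c(\nu)$, and proves (1).

For $T<T_c(\nu)$, monotonicity gives $\eta:=Ts(\nu)-f(T,\nu)>0$. Every minimizer has $\int K\dd\Sigma_\rP\le-2\eta$, and therefore $\Sigma_\rP(\{K\le-\eta\})\ge\eta/K_*$. The set $\{K\le-\eta\}$ is compact and does not contain the origin. Choose $\varphi\in C_c(\R^2\setminus\{0\})$ with $0\le\varphi\le1$ and $\varphi=1$ on this set. By Theorem~\ref{thm:states} and a subsequence argument,
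\[
\frac1M\sum_q\varphi(Rq)I_\Gamma(q)\ge\frac\eta{2K_*}
\]
for all equilibrium states, when $n$ is large and $M\ge M_*(n)$. The sum has $O(M/n)$ non-zero terms, which proves (2).

For (3), we first show that if $r\in(0,1)$ is small enough, then
\begin{equation}\label{eq:concave}
\iint U(x-y)g(x)g(y)\dd x\dd y<0
\end{equation}
for every non-zero, real, bounded $g$ with $\int g=0$ and support in a square of side $r$. Rescale to a unit square. In case (A),
\[
2\pi^2U(rx)/r=|x|+r^2|x|^3a(r^2|x|^2),
\]
with $a$ analytic near zero. The first term contributes $-(2\pi)^{-1}\int|p|^{-3}|\hat g|^2$. After multiplication by a smooth cut-off equal to one for $|x|\le2$, the second term has Fourier transform bounded by $Cr^2(1+|p|)^{-5}$. This gives \eqref{eq:concave}.

Let $\rP$ be a minimizer at $T=0$. Cover the plane by an independent, uniformly translated grid of squares $Q$ of side $r$. Put $g_Q(x)=\mathbf 1_Q\min(\mu,1-\mu)\,(x_1-c_Q)$, where $c_Q$ is a value of the coordinate $x_1$ on $Q$ chosen so that $\int g_Q=0$. With independent uniform signs $\epsilon_Q$, the law of $\mu+\sum_Q\epsilon_Qg_Q$ belongs to $\mathcal P_\nu$. Its energy exceeds that of $\rP$ by
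\[
\frac1{4\pi r^2}\,\E\iint U(x-y)g_Q(x)g_Q(y)\dd x\dd y .
\]
Minimality and \eqref{eq:concave} force $g_Q=0$ almost surely. Hence $\min(\mu,1-\mu)=0$ almost everywhere.
\end{proof}

\subsection{Stripes}
In Landau theory one selects stripes by comparing the quartic term on finite sums of plane waves \cite{MC}. The next identity makes this comparison for all stationary fields. It uses the function $g^2+|\nabla g|^2$, which is familiar from the theory of maximum principles \cite{Spe}.

\begin{lem}\label{lem:helm}
Let $g$ be a smooth, real, stationary random function on $\R^2$ with $\Delta g=-g$. Assume that $g$ and its derivatives have finite fourth moments, and put $e=g^2+|\nabla g|^2$. Then $\av e=2\av{g^2}$ and
\[
\av{g^4}=\frac32\av{g^2}^2+\frac38\big\langle(e-\av e)^2\big\rangle+\frac3{16}\av{|\nabla e|^2}.
\]
If $e$ equals a constant $A^2$ with $A>0$, then $g(x)=A\cos(\omega\cdot x+\alpha)$ with $|\omega|=1$.
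\end{lem}

\begin{proof}
By stationarity, divergences have mean zero. Put $G=|\nabla g|^2$. The divergences of $g\nabla g$ and $g^3\nabla g$ give $\av G=\av{g^2}$ and $3\av{g^2G}=\av{g^4}$. Next,
\[
\Delta g^2=2G-2g^2,\qquad \Delta G=2|\nabla^2g|^2-2G,
\]
so $\Delta e=2|\nabla^2g|^2-2(\Delta g)^2=-4\det\nabla^2g$. With $g_i=\partial_ig$, the form
\[
G\det\nabla^2g\ \mathrm dx_1\wedge\mathrm dx_2=\tfrac13\,\mathrm d\big(g_1^3\,\mathrm dg_2-g_2^3\,\mathrm dg_1\big)
\]
is exact. Hence $\av{G\Delta e}=0$, and
\[
\av{|\nabla e|^2}=-\av{e\Delta e}=-\av{g^2\Delta e}=-\av{e\Delta g^2}=2\av{g^4}-2\av{G^2}.
\]
It follows that $\av{e^2}=\frac53\av{g^4}+\av{G^2}=\frac83\av{g^4}-\frac12\av{|\nabla e|^2}$, which is the identity.

Suppose that $e=A^2$. Since $\Delta g=-g$, the function $g$ is not constant, so $|g|<A$ on some disc. There we write $g=A\cos\phi$ with $\sin\phi\ne0$. Then $|\nabla\phi|=1$, and $\Delta g=-g$ gives $\Delta\phi=0$. Thus $|\nabla^2\phi|^2=\frac12\Delta|\nabla\phi|^2=0$, and $\phi$ is affine. The formula for $g$ extends to $\R^2$ by analyticity.
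\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stripes}]
Write $\mu=\frac12(1+\sqrt\theta\,g)$, and let $\Sigma_g=4\Sigma_\rP/\theta$ be the spectral measure of $g$. We have
\[
s\big(\tfrac{1+\sigma}2\big)+\log2=\sum_{k\ge1}\frac{\sigma^{2k}}{2k(2k-1)}=\frac{\sigma^2}2+\frac{\sigma^4}{12}+\cdots .
\]
Since $K_*=4T_c$, this gives
\begin{equation}\label{eq:landau}
\frac{\cF_T(\rP)+T\log2}{T_c\theta^2}\ge\frac1{8T_c\theta}\int(K+K_*)\dd\Sigma_g-\frac12\av{g^2}+\frac{1-\theta}{12}\av{g^4},
\end{equation}
with equality up to $O(\theta)$ if $g$ is bounded uniformly in $\theta$. The choice $g=2\cos(p_*x_1)$ shows that for a minimizer the left side is at most $-\frac12+O(\theta)$.

For minimizers, therefore, $\av{g^4}\le C$ and $\int(K+K_*)\dd\Sigma_g=O(\theta)$. By assumption, $K+K_*$ is bounded below by a positive constant outside any neighbourhood of the circle $|p|=p_*$. So the mass of $\Sigma_g$ outside such a neighbourhood tends to zero. Let $\chi$ be a radial Schwartz function with $\hat\chi=1$ on the circle. Then
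\[
\av{(g-\chi*g)^2}\to0,\qquad\big\langle\big((\Delta+p_*^2)\chi*g\big)^2\big\rangle\to0 .
\]
All derivatives of $\chi*g$ have bounded fourth moments, so the laws of $\chi*g$ are tight in $C^\infty(\R^2)$.

Hence any sequence $\theta\to0$ has a subsequence along which $g$ converges in law in $L^2_{\mathrm{loc}}$ to a stationary field $g_0$. It satisfies $\Delta g_0=-p_*^2g_0$, and its derivatives have finite fourth moments. The bound on $\av{g^4}$ gives $\av{g^2}\to a:=\av{g_0^2}$, and $\av{g_0^4}\le\liminf\av{g^4}$ by lower semicontinuity. Apply Lemma~\ref{lem:helm} to $g_0(\cdot/p_*)$. The lower limit of \eqref{eq:landau} is then at least
\[
-\frac a2+\frac{a^2}8+\frac1{32}\big\langle(e-2a)^2\big\rangle=-\frac12+\frac{(a-2)^2}8+\frac1{32}\big\langle(e-2a)^2\big\rangle .
\]
Comparison with the upper bound proves the expansion of $f$, and shows that $a=2$ and $e=4$ almost surely. By Lemma~\ref{lem:helm}, $g_0=2\cos(p_*\omega\cdot x+\alpha)$ with random $\omega$ and $\alpha$. The squared $L^2$ distance on $|x|<r$ from $g$ to this family of functions is continuous in $g$, and it is uniformly integrable because $\av{g^4}\le C$. So its expectation tends to zero, as claimed.

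It remains to verify the assumption on $K$. In case (A) we use \eqref{eq:KA}. Let $j_{1,1}<j_{1,2}<\cdots$ be the positive zeros of $J_1$, and recall that $j_{0,1}<j_{1,1}$. The function $J_0^2+J_1^2$ has derivative $-2J_1^2/p$, so it is strictly decreasing. For $p\ge j_{1,1}$ we get
\[
\pi K(p)\ge-(J_0^2+J_1^2)(p)>-(J_0^2+J_1^2)(j_{0,1})=\pi K(j_{0,1}).
\]
All minimizing radii thus lie in $(0,j_{1,1})$. There $\pi K'=-2J_1(2J_0-J_1/p)$ vanishes exactly when $pJ_0/J_1=1/2$. This equation has only one solution in the interval, since $pJ_0/J_1=2-\sum_k2p^2/(j_{1,k}^2-p^2)$ is strictly decreasing.

In case (C) we have $2\pi K=b-X$. With $j=j_{0,1}$ and $\rho=2\sin\vartheta$, this gives
\[
2\pi\big(K(p)-K(j)\big)=b(p)+2\kappa Y_\kappa(p),\qquad Y_\kappa(p)=\int_0^{\pi/2}\frac{J_0(j\rho)-J_0(p\rho)}{\kappa+\rho}\dd\vartheta .
\]
Uniformly in $\kappa$ and $p$, we have $|Y_\kappa''|\le C$ and
\begin{equation}\label{eq:Y}
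Y_\kappa(p)\ge-C+\int_0^{\pi/2}\frac{1-J_0(p\rho)}{\kappa+\rho}\dd\vartheta\ge-C .
\end{equation}
A minimizing radius $p_\kappa$ therefore satisfies $Y_\kappa(p_\kappa)\le0$ and $b(p_\kappa)\le2C\kappa$. Let $p_0\in[0,\infty]$ be a limit point of $p_\kappa$ as $\kappa\to0$. If $p_0=\infty$, Fatou's lemma in \eqref{eq:Y} gives $Y_\kappa(p_\kappa)\to\infty$, which is impossible. So $p_0$ is a zero of $J_0$, and $Y_0(p_0)\le0$ by dominated convergence. But
\[
Y_0'(p)=\int_0^{\pi/2}J_1(2p\sin\vartheta)\dd\vartheta=\frac{\sin^2p}p
\]
and $Y_0(j)=0$, so $p_0=j$. Finally, $b''(j)>0$ and $|Y_\kappa''|\le C$. Hence for small $\kappa$ the function $K$ is strictly convex on a fixed neighbourhood of $j$, and the minimizing radius is unique.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} I.~L. Aleiner and L.~I. Glazman, \emph{Two-dimensional electron liquid in a weak magnetic field}, Phys. Rev. B 52 (1995), 11296.

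\bibitem{DF} P. Diaconis and D. Freedman, \emph{Finite exchangeable sequences}, Ann. Probab. 8 (1980), 745--764.

\bibitem{Fog} M.~M. Fogler, \emph{Stripe and bubble phases in quantum Hall systems}, arXiv:cond-mat/0111001.

\bibitem{FK} M.~M. Fogler and A.~A. Koulakov, \emph{Laughlin liquid to charge-density-wave transition at high Landau levels}, Phys. Rev. B 55 (1997), 9326.

\bibitem{FKS} M.~M. Fogler, A.~A. Koulakov and B.~I. Shklovskii, \emph{Ground state of a two-dimensional electron liquid in a weak magnetic field}, Phys. Rev. B 54 (1996), 1853.

\bibitem{FLS} S. Fournais, M. Lewin and J.~P. Solovej, \emph{The semi-classical limit of large fermionic systems}, Calc. Var. Partial Differential Equations 57 (2018), 105.

\bibitem{FM} S. Fournais and P.~S. Madsen, \emph{Semi-classical limit of confined fermionic systems in homogeneous magnetic fields}, Ann. Henri Poincar\'e 21 (2020), 1401--1449.

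\bibitem{FPA} H. Fukuyama, P.~M. Platzman and P.~W. Anderson, \emph{Two-dimensional electron gas in a strong magnetic field}, Phys. Rev. B 19 (1979), 5211.

\bibitem{GP} D.~J. Gates and O. Penrose, \emph{The van der Waals limit for classical systems. I. A variational principle}, Comm. Math. Phys. 15 (1969), 255--276.

\bibitem{Hal83} F.~D.~M. Haldane, \emph{Fractional quantization of the Hall effect: a hierarchy of incompressible quantum fluid states}, Phys. Rev. Lett. 51 (1983), 605.

\bibitem{Hal85} F.~D.~M. Haldane, \emph{Many-particle translational symmetries of two-dimensional electrons at rational Landau-level filling}, Phys. Rev. Lett. 55 (1985), 2095.

\bibitem{HS} E. Hewitt and L.~J. Savage, \emph{Symmetric measures on Cartesian products}, Trans. Amer. Math. Soc. 80 (1955), 470--501.

\bibitem{KFS} A.~A. Koulakov, M.~M. Fogler and B.~I. Shklovskii, \emph{Charge density wave in two-dimensional electron liquid in weak magnetic field}, Phys. Rev. Lett. 76 (1996), 499.

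\bibitem{LP} J.~L. Lebowitz and O. Penrose, \emph{Rigorous treatment of the van der Waals-Maxwell theory of the liquid-vapor transition}, J. Math. Phys. 7 (1966), 98--113.

\bibitem{LMT} M. Lewin, P.~S. Madsen and A. Triay, \emph{Semi-classical limit of large fermionic systems at positive temperature}, J. Math. Phys. 60 (2019), 091901.

\bibitem{Lieb} E.~H. Lieb, \emph{Quantum-mechanical extension of the Lebowitz-Penrose theorem on the van der Waals theory}, J. Math. Phys. 7 (1966), 1016--1024.

\bibitem{LSY} E.~H. Lieb, J.~P. Solovej and J. Yngvason, \emph{Ground states of large quantum dots in magnetic fields}, Phys. Rev. B 51 (1995), 10646.

\bibitem{Lilly} M.~P. Lilly, K.~B. Cooper, J.~P. Eisenstein, L.~N. Pfeiffer and K.~W. West, \emph{Evidence for an anisotropic state of two-dimensional electrons in high Landau levels}, Phys. Rev. Lett. 82 (1999), 394.

\bibitem{Lin} G. Lindblad, \emph{Completely positive maps and entropy inequalities}, Comm. Math. Phys. 40 (1975), 147--151.

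\bibitem{MC} R. Moessner and J.~T. Chalker, \emph{Exact results for interacting electrons in high Landau levels}, Phys. Rev. B 54 (1996), 5006; arXiv:cond-mat/9606177.

\bibitem{Per} D. P\'erice, \emph{Multiple Landau level filling for a large magnetic field limit of 2D fermions}, J. Math. Phys. 65 (2024), 021902.

\bibitem{RHY} E.~H. Rezayi, F.~D.~M. Haldane and K. Yang, \emph{Charge-density-wave ordering in half-filled high Landau levels}, Phys. Rev. Lett. 83 (1999), 1219; arXiv:cond-mat/9903258.

\bibitem{Spe} R. Sperb, \emph{Maximum Principles and Their Applications}, Academic Press, 1981.

\bibitem{Sze} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.

\bibitem{TK} S.~A. Trugman and S. Kivelson, \emph{Exact results for the fractional quantum Hall effect with general interactions}, Phys. Rev. B 31 (1985), 5280.

\end{thebibliography}

\end{document}
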